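\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\title[Uniform Mordell--Lang over function fields]{A uniform Mordell--Lang theorem over function fields with optimal dependence on the degree}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Pro}[Thm]{Proposition}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\dv}{div}
\begin{document}

\begin{abstract}
Let $A$ be a polarized abelian variety with trace zero over a function field of characteristic $0$. We show that the points of a subgroup of rank $r$ on an $n$-dimensional subvariety $X\subseteq A$ of degree $d$ are covered by $c(n)^{1+r}d^{n+1}$ cosets contained in $X$. The constant $c(n)$ is effective and depends on $n$ alone, and the exponent $n+1$ is optimal. The proof combines Manin maps, Ax's transcendence theorem and the extension of pluricanonical forms. We also obtain the bound $c(n)d^{n+1}$ for the number of small points on proper subvarieties of simple abelian varieties of large height over number fields.
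\end{abstract}
\maketitle

\section{Introduction}

In the 1960s Lang proposed a common generalization of the conjectures of Mordell and of Manin--Mumford. Let $A$ be an abelian variety over an algebraically closed field $K$ of characteristic $0$, let $X\subseteq A$ be a subvariety and let $\Gamma\subseteq A(K)$ be a subgroup of finite rank $r=\dim_{\mathbb Q}\Gamma\otimes\mathbb Q$. Then
\[X(K)\cap\Gamma\subseteq (x_1+B_1)\cup\dots\cup(x_N+B_N)\subseteq X\]
for finitely many \emph{cosets} $x_i+B_i$, that is, translates of abelian subvarieties. This is now a theorem of Raynaud \cite{Ray83}, Hindry \cite{Hin88} and Faltings \cite{Fal94}. Much of the later work concerns the size of $N$. To discuss it, we fix an ample line bundle $L$ on $A$ and write $g=\dim A$, $n=\dim X$ and $d=L^n\cdot X$. Subvarieties are closed and irreducible unless stated otherwise.

\subsection*{Uniformity}
R\'emond \cite{Rem00} gave an explicit bound for $N$ which involves the height of $A$. David and Philippon \cite{DP07} removed the height for powers of an elliptic curve. Following the work of Dimitrov, Gao and Habegger \cite{DGH21} and K\"uhne \cite{Kuh21} on curves, Gao, Ge and K\"uhne \cite{GGK21} proved $N\le c(g,d)^{1+r}$ in general. Their theorem gives no information on the growth of $c(g,d)$, and they ask for explicit bounds.

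\subsection*{Curves in their Jacobians}
Here $n=1$ and $d=g$. Looper, Silverman and Wilms \cite{LSW} showed that a non-isotrivial curve over a function field of any characteristic contains at most $16g^2+32g+124$ torsion points. Yu, Yuan and Zhou \cite{YYZ26} proved $N\le 10^{13}g^8(1+3\log g/g)^r$ for all curves in characteristic $0$. In particular the base of the exponential tends to $1$, which answered a question of Gao and Habegger. Both proofs rest on Zhang's admissible pairing on a curve.

\subsection*{Differential algebra}
Over function fields, Buium \cite{Bui92,Bui93} obtained effective bounds in all dimensions by enlarging $\Gamma$ to the solution set of a differential equation. Hrushovski and Pillay \cite{HP00} developed this into a general counting method. Binyamini \cite{Bin17} then reached the natural order of growth in the degrees of the equations of $X$, with constants depending on the ambient group and on $r$. These arguments count points in jet spaces whose dimension grows with $g$.\\

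We determine the optimal dependence of $N$ on $d$ over function fields of characteristic $0$, with a constant that depends neither on $A$ nor on its dimension. Let $k\subseteq K$ be algebraically closed fields. We say that $A$ has \emph{trace zero} if it receives no non-zero homomorphism from an abelian variety defined over $k$.

\begin{Thm}\label{mainthm}
For every $n\ge1$ there is an effectively computable constant $c(n)$ with the following property. Let $k\subseteq K$ be algebraically closed fields of characteristic $0$, let $A$ be an abelian variety over $K$ with trace zero, and let $L$ be an ample line bundle on $A$. If $X\subseteq A$ is a subvariety of dimension $n$ and degree $d$ and $\Gamma\subseteq A(K)$ has rank $r$, then $X(K)\cap\Gamma$ is covered by at most
\[c(n)^{1+r}\,d^{n+1}\]
cosets contained in $X$. In particular, $X$ contains at most $c(n)d^{n+1}$ maximal torsion cosets.

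If moreover $A$ is simple of dimension $g>n$, then $\#X(K)\cap\Gamma\le c(n)^{1+r/g}d^{n+1}$.
\end{Thm}

No assumption is made on the singularities of $X$. The exponent $n+1$ cannot be lowered, even for $r=0$. Indeed, let $A$ be simple of dimension $n+1$ and let $X_0\in|3L|$ be smooth and contain $0$. Then $[l]^{-1}X_0$ is smooth and connected, has degree $l^2\deg X_0$, contains no coset of positive dimension, and contains the $l^{2n+2}$ points of $A[l]$. The last assertion of the theorem shows that, for simple $A$, the base of the exponential tends to $1$ in every dimension $n$.

Taking $k=\overline{\mathbb Q}$ gives a statement on complex abelian varieties.

\begin{Cor}\label{cor}
The bounds of Theorem \ref{mainthm} hold for every complex abelian variety none of whose non-zero abelian subvarieties can be defined over $\overline{\mathbb Q}$. For instance, a curve of degree $d$ in such an abelian variety is either a coset or contains at most $c(1)d^2$ torsion points.
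\end{Cor}

Theorem \ref{mainthm} is a case of a result for arbitrary trace. A subvariety of $A$ is \emph{special} if it is a translate of $\pi^{-1}(h(Y_{0,K}))$, where $\pi\colon A\to A/B$ is the quotient by an abelian subvariety, $Y_0$ is a subvariety of an abelian variety $A_0$ over $k$, and $h\colon A_{0,K}\to A/B$ is a homomorphism. The \emph{relative rank} of $\Gamma$ is
\[\rho(\Gamma)=\max_\psi\frac{\rk\psi(\Gamma)}{\dim A'},\]
where $\psi\colon A\to A'$ runs over the surjections onto non-zero abelian varieties. Thus $\rho(\Gamma)\le r$, and $\rho(\Gamma)=r/g$ if $A$ is simple.

\begin{Thm}\label{thm_general}
Let $k\subseteq K$ be algebraically closed fields of characteristic $0$ and let $(A,L)$ be any polarized abelian variety over $K$. For every subvariety $X\subseteq A$ of dimension $n\ge 1$ and degree $d$ and every subgroup $\Gamma\subseteq A(K)$ of finite rank, $X(K)\cap\Gamma$ is covered by at most $c(n)^{1+\rho(\Gamma)}d^{n+1}$ special subvarieties contained in $X$.
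\end{Thm}

For a non-isotrivial curve in its Jacobian and $r=0$, this is the quadratic bound of \cite{LSW} in characteristic $0$, with a larger constant. Over $\overline{\mathbb Q}$ we obtain the same count once the stable Faltings height $h_{\operatorname{Fal}}$ is large.

\begin{Thm}\label{thm_numberfields}
For all $n,d\ge1$ there are $\epsilon>0$ and $C>0$ with the following property. Let $A$ be a simple abelian variety over $\overline{\mathbb Q}$, let $L$ be symmetric and ample with N\'eron--Tate height $\hat h_L$, and let $X\subsetneq A$ be a subvariety of dimension $n$ and degree $d$. Then
\[\#\{x\in X(\overline{\mathbb Q})\mid \hat h_L(x)\le\epsilon\, h_{\operatorname{Fal}}(A)-C\}\le c(n)d^{n+1}.\]
\end{Thm}

Our method says nothing about abelian varieties of bounded height over $\overline{\mathbb Q}$, or about positive characteristic. We do not make $\epsilon$ and $C$ explicit, and we do not claim that the dependence on $r$ is optimal.

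As in Buium's work, we replace $\Gamma$ by the common kernel of the Manin maps \cite{Man63} that vanish on it. These are differential operators of order up to $g+r+1$. The first new point is that the operators of order about $(1+\rho(\Gamma))(n+2)$ already force the first derivative of a point of $X$ to be algebraic over the point itself, away from a divisor. This follows from Ax's theorem. All other Manin maps can then be rewritten as equations of the first order, and $g$ enters only through their degrees.

We count the solutions of these equations by lowering the dimension step by step, as in \cite{HP00}. The second new point is to measure the varieties that occur by the volume $v$ of an adjoint line bundle. By Takayama's extension theorem each step then costs only a constant factor, whatever the singularities. If $X$ generates $A$, the outcome is
\[N\le c_1(n)^{1+\rho(\Gamma)}g^n\,v(X),\qquad g^n\,v(X)\le c_2(n)\,d^{n+1}.\]
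The second inequality is of Castelnuovo type, and it removes exactly the power of $g$ lost in the first.

\subsection*{Outline}
Section \ref{sec_volumes} introduces the adjoint volume and proves the two inequalities we need for it. Section \ref{sec_manin} treats Manin maps. The equations of small order are studied in Section \ref{sec_ax}, and the resulting first order system in Section \ref{sec_firstorder}. Theorems \ref{mainthm} and \ref{thm_general} are proved in Section \ref{sec_proof}, and Theorem \ref{thm_numberfields} in Section \ref{sec_numberfields}.

\section{Adjoint volumes}\label{sec_volumes}

This section sets up our measure for the size of a variety and of a function on it. We refer to \cite{Laz04} for volumes and vanishing theorems. Until the end of Section \ref{sec_firstorder}, $K$ is a differentially closed field of characteristic $0$, with derivation $\partial a=a'$ and field of constants $k$. Thus a finite system of differential equations and inequations over $K$ which is solvable in some differential extension field is solvable in $K$. We fix $n\ge1$, write line bundles additively and omit pullbacks from the notation.

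Let $Y$ be an irreducible projective variety of dimension $m\le n$ and let $H$ be an ample and globally generated line bundle on $Y$. Let $Y^{\mathrm{nor}}$ be the normalization, and let $\widetilde Y\to Y^{\mathrm{nor}}$ be a resolution which is an isomorphism over the smooth locus. We denote canonical divisors by $\mathcal K$. The \emph{adjoint volume} of $Y$ is
\[v(Y)=\vol\bigl(\mathcal K_{\widetilde Y}+(n+2)H\bigr).\]
It can be computed on any resolution. For a point we put $v(Y)=1$.

Let $m\ge1$. A \emph{chart} of $Y$ is a choice of sections $s_0,\dots,s_m$ of $H$ without a common zero. Every non-zero $s_0$ is part of a chart. A chart defines a finite surjection $Y\to\mathbb P^m$ and functions $x_i=s_i/s_0$. Let $R$ be the divisor of $s_0^{n+2}dx_1\wedge\dots\wedge dx_m$ on $\widetilde Y$. Then
\[R=\operatorname{Ram}(\widetilde Y/\mathbb P^m)+(n+1-m)\dv(s_0).\]
In particular $R\ge\dv(s_0)$, so $v(Y)=\vol(R)\ge1$. The open set $V=\widetilde Y\setminus R$ is \'etale over $\mathbb A^m$. By Zariski's main theorem it is identified with the locus where $Y^{\mathrm{nor}}$ is \'etale over $\mathbb A^m$. For $h\ge0$ we set
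\[E_h=H^0(\widetilde Y,\mathcal O(hR))\subseteq\mathcal O(V).\]
These spaces increase with $h$ and satisfy $E_hE_{h'}\subseteq E_{h+h'}$. We have $s/s_0\in E_1$ for every section $s$ of $H$.

Put $\partial_i=\partial/\partial x_i$ for $1\le i\le m$, and let $\partial_0$ be the derivation of $K(Y)$ which extends $\partial$ and kills the $x_i$. For $f\in\mathcal O(V)$ and a point $y$ of $V$ with values in a differential extension field of $K$, we have
\begin{equation}\label{equ_chain}
f(y)'=(\partial_0f)(y)+\sum_{i=1}^m(\partial_if)(y)\,x_i(y)'.
\end{equation}

\begin{Lem}\label{lem_poles}
Let $T$ be a component of $R$ of multiplicity $e$. Let $t_1,\dots,t_m$ be \'etale coordinates at its generic point, with $t_1$ an equation of $T$. Then for $0\le i\le m$ and $f\in K(Y)$,
\[\ord_T(\partial_it_j)\ge-e\quad\text{and}\quad\ord_T(\partial_if)\ge\ord_T(f)-2e.\]
In particular, $\partial_iE_h\subseteq E_{h+2}$.
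\end{Lem}
\begin{proof}
Let $\partial_0^t$ extend $\partial$ and kill the $t_j$. It preserves the local ring of $T$, and
\[\partial_i=\delta_{i0}\partial_0^t+\sum_j(\partial_it_j)\frac{\partial}{\partial t_j}.\]
Apply this to the coordinates $z_1,\dots,z_m$ of a standard affine open subset of $\mathbb P^m$ meeting the image of $T$. The functions $\partial_iz_a$ are polynomials in $z$, and $\det(\partial z_a/\partial t_j)$ has order at most $e$ along $T$. Cramer's rule gives the first inequality. Hence $\partial_i$ lowers the order along $T$ by at most $e+1\le2e$.
\end{proof}

We shall use the following case of Takayama's extension theorem \cite[Theorem 4.1]{Tak06}. Let $T$ be a smooth prime divisor on a smooth projective variety $Z$, and let $M$ be a nef line bundle which is $\mathbb Q$-linearly equivalent to the sum of an ample $\mathbb Q$-divisor and an effective $\mathbb Q$-divisor not containing $T$. Then
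\begin{equation}\label{equ_takayama}
H^0(Z,j(\mathcal K_Z+T+M))\longrightarrow H^0(T,j(\mathcal K_T+M))
\end{equation}
is surjective for all $j\ge1$. We write $V_f$ for the locus in $V$ where $f\ne0$.

\begin{Pro}\label{pro_descent}
Let $0\ne f\in E_h$. There are subvarieties $Y_1,\dots,Y_q\subset Y$ of dimension $m-1$ which, together with the image of $V_f$, cover $Y$, and which satisfy
\[\sum_{i=1}^qv(Y_i)\le(h+2)^m\,v(Y).\]
\end{Pro}
\begin{proof}
By purity of the branch locus, $Y^{\mathrm{nor}}\setminus V_f$ has pure codimension one. We take for $Y_i$ the images of its components. Blow up $\widetilde Y$ further, to get a smooth variety $Z$ on which the strict transforms $T_i$ of these components are smooth and disjoint. Let $R$ now be the divisor of $s_0^{n+2}dx_1\wedge\dots\wedge dx_m$ on $Z$, and put $T=\sum T_i$. Then $T\le\dv(f)+(h+1)R$, so
\[\vol(R+T)\le(h+2)^mv(Y).\]
This proves the proposition for $m=1$. Let $m\ge2$.

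By the Grauert--Riemenschneider and Kawamata--Viehweg vanishing theorems, the direct image of $\mathcal O(R)$ on $Y^{\mathrm{nor}}$ is $0$-regular with respect to $H$. It is therefore globally generated, and some section $s$ of $\mathcal O(R)$ vanishes identically on none of the $T_i$. As $T_i$ is not exceptional over $Y^{\mathrm{nor}}$, we can apply \eqref{equ_takayama} with $M=(n+2)H$.

Let $1\le j\le l$. Extend a section of $j(\mathcal K_{T_i}+M)$ to a section of $j(R+T_i)$, and multiply it by $s^{l-j}$ and by the canonical section of $j(T-T_i)$. The product vanishes on the other components of $T$. Hence
\[h^0(Z,lR+jT)-h^0(Z,lR+(j-1)T)\ge\sum_ih^0(T_i,j(\mathcal K_{T_i}+M)).\]
Summing over $j$ and letting $l\to\infty$ gives $\vol(R+T)\ge\sum_i\vol(\mathcal K_{T_i}+M)$. Finally $\vol(\mathcal K_{T_i}+M)\ge v(Y_i)$, because $T_i\to Y_i$ is generically finite.
\end{proof}

On subvarieties of a polarized abelian variety $(A,L)$ we always use the very ample line bundle $H=3L$. For curves, the following application of Castelnuovo's bound is due to Debarre \cite{Deb94}.

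\begin{Lem}\label{lem_castelnuovo}
Let $X\subseteq A$ have dimension $n$ and degree $d$, and assume that $X-X$ generates $A$. Put $\delta=3^nd$. Then $g\le\delta$ and $g^nv(X)\le5^n\delta^{n+1}$.
\end{Lem}
\begin{proof}
The intersection $C\subseteq\widetilde X$ of $n-1$ general members of $|H|$ is a smooth irreducible curve, which maps birationally onto a curve of $H$-degree $\delta$ in $A$. A non-zero quotient of $A$ does not contract $X$. Since $H$ is ample on $X$, it does not contract $C$ either. Hence $\operatorname{Pic}^0(A)\to\operatorname{Pic}^0(C)$ has finite kernel.

Let $\Theta\in|L|$, fix a general $b\in A$, and restrict the sums of translates $\Theta_a+\Theta_b+\Theta_{-a-b}\in|H|$ to $C$ for general $a\in A$. The restriction determines $\Theta_a|_C$, and hence $a$, up to finitely many possibilities. So the image of $C$ spans a projective space of dimension $q\ge g$. We have $2\le q\le\delta$, and by Castelnuovo's bound the genus $\gamma$ of $C$ is at most $\delta^2/(2q-2)\le\delta^2/g$. Adjunction gives
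\[R\cdot H^{n-1}=2\gamma-2+3\delta\le5\delta^2/g.\]
By Fujita approximation and the Khovanskii--Teissier inequality, we have $\vol(R)\le(R\cdot H^{n-1})^n/\delta^{n-1}$. The lemma follows.
\end{proof}

\section{Manin maps}\label{sec_manin}

Here we construct the differential equations satisfied by $\Gamma$, following Manin and Buium, and bound their poles in a chart. Let $A$ be an abelian variety of dimension $g$ over $K$, let $\Omega_A$ be its space of invariant $1$-forms, and let
\[0\to U\to A^\natural\to A\to0\]
be its universal vector extension, so that $U\cong\mathbb G_a^g$. The derivation $\partial$ has a unique extension to $\mathcal O_{A^\natural}$ compatible with the group law, see \cite[Sections 2 and 3]{BP10}. For every differential extension field $F$ of $K$ it defines the \emph{logarithmic derivative}
\[\ell\colon A^\natural(F)\to\Lie(A^\natural)\otimes_KF.\]
This is a group homomorphism, and it is functorial in $A$. If $\sigma$ is a morphism to $A^\natural$ from a variety with \'etale coordinates $t_j$, then
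\begin{equation}\label{equ_ell}
\ell(\sigma(y))=h_0(y)+\sum_jh_j(y)\,t_j(y)',
\end{equation}
where the $h_j$ are regular and $\sum_{j\ge1}h_jdt_j$ is the pullback of the Maurer--Cartan form. We fix a basis of $\Lie(A^\natural)$ extending a basis of $U$ and let $\partial$ act on coordinates. The restriction of $\ell$ to $U$ is then the sum of $\partial$ and a linear map.

Consider an operator $\Lambda=\sum_{i<l}\lambda_i\partial^i$, where the $\lambda_i$ are linear forms on $\Lie(A^\natural)$, such that $\Lambda\circ\ell$ vanishes identically on $U$. It induces homomorphisms $\mu\colon A(F)\to F$. We call $\mu$ a \emph{Manin map of order $l$}, allowing $\lambda_{l-1}=0$. The form $\lambda_{l-1}$ vanishes on $U$. It is therefore an element of $\Omega_A$, the \emph{symbol} of $\mu$. Let $W_l(A,\Gamma)\subseteq\Omega_A$ be the space of symbols of the Manin maps of order $l$ which vanish on $\Gamma$.

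\begin{Lem}\label{lem_symbols}
Let $\rho\ge\rho(\Gamma)$. For every abelian subvariety $B\subseteq A$, the image of $W_l(A,\Gamma)$ in $\Omega_B$ has codimension at most $(1+\rho)\dim(B)/l$.
\end{Lem}
\begin{proof}
First let $B=A$. The operators $\Lambda$ form a $K$-vector space of dimension $2gl$. The vanishing of $\Lambda\circ\ell$ on $U$ amounts to $g(l+1)$ linear conditions, and the vanishing of $\mu$ on $\Gamma$ to $r=\rk\Gamma$ more. Filtering by the order, we get
\[\sum_{i=1}^l\dim W_i(A,\Gamma)\ge gl-g-r.\]
Composition with $\partial$ shows that $W_i\subseteq W_{i+1}$. Hence $l\codim W_l\le g+r\le(1+\rho)g$.

In general, choose $p\colon A\to B$ whose restriction to $B$ is multiplication by a non-zero integer. Then $p^*W_l(B,p\Gamma)\subseteq W_l(A,\Gamma)$ and $\rho(p\Gamma)\le\rho$, so the first case applies to $B$.
\end{proof}

Let $A^\Gamma\subseteq A(K)$ be the common kernel of all Manin maps vanishing on $\Gamma$. It contains $\Gamma$, and $\psi(A^\Gamma)\subseteq(A')^{\psi\Gamma}$ for every homomorphism $\psi\colon A\to A'$. If $l>(1+\rho)g$, then $W_l(A,\Gamma)=\Omega_A$. By subtracting derivatives of Manin maps of order $l$ from those of higher order, we see that the former already define $A^\Gamma$. They express the $l$-th derivatives of local coordinates in terms of the lower ones, so $A^\Gamma$ is a differential algebraic group of finite dimension.

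We can therefore use the differential form of the Mordell--Lang theorem. It is due to Buium \cite{Bui92} for trace zero and to Hrushovski \cite{Hru96} in general. It is the statement on which their proofs for finite rank groups are based; see also \cite{Pil04}.

\begin{Thm}[Buium, Hrushovski]\label{thm_buium}
Let $G\subseteq A(K)$ be a differential algebraic subgroup of finite dimension. A subvariety $Z\subseteq A$ in which $Z(K)\cap G$ is Zariski dense is special.
\end{Thm}

Now let $Y$ be a variety with a chart. We introduce variables $x_i^{(j)}$ of \emph{weight} $j$, for $1\le i\le m$ and $j\ge1$. By \eqref{equ_chain}, differentiation along points of $V$ acts on $\mathcal O(V)[x_i^{(j)}]$ as
\[D=\partial_0+D_0,\qquad D_0=\sum_ix_i'\partial_i+\sum_{i,j}x_i^{(j+1)}\frac{\partial}{\partial x_i^{(j)}}.\]
The derivation $\partial_0$ preserves the weight, and $D_0$ raises it by one. For a $1$-form $\omega=\sum a_idx_i$ we write $\omega(x')=\sum a_ix_i'$.

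\begin{Lem}\label{lem_localform}
Let $\phi\colon Y\to A$ be a morphism and let $\mu$ be a Manin map of order $l$ with symbol $\omega$. On $V$, the map $\mu\circ\phi$ is given by a polynomial $P_\mu$ in the $x_i^{(j)}$ of weight at most $l$ with coefficients in $E_{2l}$. Its part of weight $l$ is $D_0^{l-1}(\phi^*\omega)(x')$.
\end{Lem}
\begin{proof}
Zariski locally on $\widetilde Y$, the map $\phi$ lifts to $A^\natural$. Applying $\Lambda$ to \eqref{equ_ell} gives a polynomial with the stated weight and leading part. These polynomials glue over $V$, since a differential polynomial is determined by its values at the points with coordinates in $K$. Let $T$ be a component of $R$ of multiplicity $e$, and use a lift defined at its generic point. By Lemma \ref{lem_poles}, the coefficients of \eqref{equ_ell} as a polynomial in $x'$ have order at least $-e$ along $T$, and each application of $D$ lowers this by at most $2e$.
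\end{proof}

\section{An application of Ax's theorem}\label{sec_ax}

Our aim in this section is to derive first order equations from Manin maps whose order is independent of $g$. We fix $(A,L)$, $\Gamma$ and $\rho\ge\rho(\Gamma)$. A quantity is \emph{moderate} if it is at most $c^{1+\rho}$ for an effectively computable $c$ depending only on $n$. We put
\[\nu=\lceil(1+\rho)(n+2)\rceil.\]

Let $Y\subseteq A$ be a subvariety of dimension $m\le n$ which is not a coset, and fix a chart. Let $\bar A$ be the quotient of $A$ by the identity component of the stabilizer of $Y$. We write $\phi\colon Y\to\bar A$ for the projection and $\bar\Gamma$ for the image of $\Gamma$. Then $\bar Y=\phi(Y)$ has finite stabilizer and dimension $u\ge1$, and $\rho(\bar\Gamma)\le\rho$. After renumbering the $x_i$, we can find $\omega_1,\dots,\omega_u\in\Omega_{\bar A}$ with
\begin{equation}\label{equ_J}
J=\frac{\phi^*(\omega_1\wedge\dots\wedge\omega_u)\wedge dx_{u+1}\wedge\dots\wedge dx_m}{dx_1\wedge\dots\wedge dx_m}\ne0.
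\end{equation}
The numerator becomes regular after multiplication by $s_0^{n+2}$, so $J\in E_1$. We call $y\in V(K)$ a \emph{solution} if
\[\phi(y)\in\bar A^{\bar\Gamma}\quad\text{and}\quad x_i(y)'=0\ \text{ for }i>u.\]
Accordingly, we set the variables $x_i^{(j)}$ with $i>u$ equal to zero.

Let $F$ be an algebraic closure of $K(Y)$. An \emph{arc} is a $K$-homomorphism $\gamma\colon K(Y)\to F[[t]]$ which is the inclusion modulo $t$ and fixes $x_{u+1},\dots,x_m$. Arcs correspond bijectively to families $\xi=(\xi_{ij})$ in $F$ through
\[\gamma(x_i)=x_i+\sum_{j\ge1}\xi_{ij}\frac{t^j}{j!}\qquad(1\le i\le u).\]
We regard an arc as a formal curve through the generic point of $Y$. Put $W=\phi^*W_\nu(\bar A,\bar\Gamma)$. For $\omega=\sum a_idx_i\in W$ we write $a(\omega)=(a_1,\dots,a_u)$ and
\begin{equation}\label{equ_taylor}
\omega(\dot\gamma)=\sum_{i\le u}\gamma(a_i)\,\partial_t\gamma(x_i)=\sum_{j\ge0}\bigl(D_0^j\omega(x')\bigr)(\xi)\,\frac{t^j}{j!}.
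\end{equation}

We need Ax's theorem \cite{Ax72}, see also \cite{Kir09}, in the following form. Let $B$ be a non-zero abelian variety over $F$, and let $\beta\in B(F[[t]])$ lie in no coset of a proper abelian subvariety defined over $F$. Then the coordinates of $\beta$ and the integrals $\int\beta^*\omega$, for $\omega\in\Omega_B$, generate a field of transcendence degree at least $\dim B+1$ over $F$.

\begin{Lem}\label{lem_ax}
An arc $\gamma$ such that $\omega(\dot\gamma)$ is a polynomial in $t$ for all $\omega\in W$ is constant. Moreover, the vectors $a(\omega)$ with $\omega\in W$ span $K(Y)^u$.
\end{Lem}
\begin{proof}
Let $Z\subseteq\bar Y_F$ be the Zariski closure of the image of $\gamma$. Let $B$ be the abelian subvariety generated by $Z-Z$. It is defined over $K$. Suppose that $b=\dim B>0$. By Lemma \ref{lem_symbols}, the image of $W_\nu(\bar A,\bar\Gamma)$ in $\Omega_B$ has codimension $\kappa\le b/(n+2)$. The integrals of the forms in this image lie in $F[t]$. Thus Ax's theorem yields
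\[b+1\le\dim Z+\kappa+1.\]
As $\dim Z\le n$, we get $b<n+1$. Hence $\kappa=0$, and then $\dim Z=b$. So $Z$ is a coset of $B$ through the generic point of $\bar Y$, and $B$ stabilizes $\bar Y$. This is a contradiction. The image of $\gamma$ in $\bar A$ is therefore constant, and so is $\gamma$ by \eqref{equ_J}.

If the $a(\omega)$ did not span, some non-zero vector field $\theta=\sum_{i\le u}c_i\partial_i$ would be annihilated by $W$. The arc $\exp(t\theta)$ would contradict the first assertion.
\end{proof}

We fix $\eta_1,\dots,\eta_u\in W$ such that the $a(\eta_i)$ form a basis. The next lemma makes Lemma \ref{lem_ax} effective. It uses the device of differentiating with respect to the generic point, familiar from \cite{EKL95}.

\begin{Lem}\label{lem_contact}
Let $\gamma$ be an arc such that each $\eta_i(\dot\gamma)$ is a polynomial of degree at most $\nu-2$. Let $\omega\in W$, and assume that the coefficient of $t^j$ in $\omega(\dot\gamma)$ vanishes for $\nu-1\le j<(n+1)\nu$. Then $\omega(\dot\gamma)$ is a polynomial.
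\end{Lem}
\begin{proof}
Let $\partial_1,\dots,\partial_u$ act on the coefficients of elements of $F[[t]]$. For $\eta=\sum a_idx_i\in W$, put
\[S_0(\eta)=\eta(\dot\gamma),\qquad S_p(\eta)=\sum_{i\le u}\gamma(a_i)\,\partial_p\gamma(x_i)\quad(1\le p\le u).\]
Since $\eta$ is closed, the chain rule gives $\partial_tS_p(\eta)=\partial_pS_0(\eta)$. The value of $S_p(\eta)$ at $t=0$ is $a_p$. Hence all $S_p(\eta_i)$ are polynomials of degree less than $\nu$. For the same reason we can write $S_p(\omega)=G_p+C_p$ for $0\le p\le u$, where $G_p$ is a polynomial of degree less than $\nu$, $\ord_tC_0\ge(n+1)\nu$, and $C_p=\int_0^t\partial_pC_0$ for $p\ge1$.

The rows $(S_0,\dots,S_u)$ attached to $\eta_1,\dots,\eta_u,\omega$ are combinations of the $u$ rows $(\partial_t,\partial_1,\dots,\partial_u)\gamma(x_i)$, so their determinant vanishes. Expansion along the last row gives
\[\sum_{p=0}^u\Delta_pC_p=-\sum_{p=0}^u\Delta_pG_p.\]
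The cofactors $\Delta_p$ are polynomials of degree less than $u\nu$, and $\Delta_0(0)=\pm\det(a(\eta_i))\ne0$. The right hand side is a polynomial of degree less than $(n+1)\nu$. If $C_0\ne0$, then $\ord_tC_p>\ord_tC_0$ for $p\ge1$, so the left hand side is non-zero of order at least $(n+1)\nu$. Therefore $C_0=0$.
\end{proof}

\begin{Lem}\label{lem_graded}
Let $I\subseteq K(Y)[x_i^{(j)}]$ be the ideal generated by the $D_0^j\omega(x')$ with $\omega\in W$ and $j\ge\nu-1$. Then $I$ contains every monomial of weight greater than $w=n(n+1)\nu^2$.
\end{Lem}
\begin{proof}
The generators with $\omega\in\{\eta_1,\dots,\eta_u\}$ successively express the variables of weight at least $\nu$ in terms of the others. The quotient by these generators is thus the polynomial ring in the $u(\nu-1)$ variables of weight less than $\nu$. By \eqref{equ_taylor} and Lemmas \ref{lem_contact} and \ref{lem_ax}, the images in this ring of the generators of weight at most $(n+1)\nu$ have no common zero over $F$ except the origin.

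Substitute $x_i^{(j)}=z_{ij}^j$. By Macaulay's theorem, forms of degree at most $e$ in $N$ variables without a non-trivial common zero generate all forms of degree greater than $N(e-1)$. The ring $K(Y)[z_{ij}]$ is faithfully flat over $K(Y)[z_{ij}^j]$, so this conclusion descends.
\end{proof}

Let $Q$ be the number of monomials of weight at most $w+1$. From the generating function of partitions we get
\[Q\le e^{(w+1)/\nu}\prod_{j\ge1}(1-e^{-j/\nu})^{-n}\le\exp\Bigl(\frac{w+1}{\nu}+\frac{\pi^2n\nu}6\Bigr)\le\exp\bigl((n+2)^2\nu\bigr).\]
So $Q$ is moderate.

\begin{Pro}\label{pro_algebraic}
There are a moderate integer $b\ge2$, a function $0\ne f\in E_b$ and polynomials $p_1,\dots,p_u$ in one variable $T$, of moderate positive degree and with coefficients in $E_b$, such that:
\begin{enumerate}
\item[(i)] The function $J$, the leading coefficients of the $p_i$ and the resultants $\operatorname{Res}(p_i,\partial_Tp_i)$ are non-zero, and their inverses lie in $f^{-1}E_b$.
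\item[(ii)] Every solution $y\in V_f(K)$ satisfies $p_i(y,x_i(y)')=0$ for $1\le i\le u$.
\end{enumerate}
\end{Pro}
\begin{proof}
Consider the products $\mathfrak m\cdot D^jP_\mu$, where $\mu$ is a Manin map of $\bar A$ of order $\nu$ vanishing on $\bar\Gamma$, and $\mathfrak m$ is a monomial of weight $w+1-\nu-j$. They vanish at all solutions. By Lemmas \ref{lem_poles} and \ref{lem_localform} they have weight at most $w+1$ and coefficients in $E_{2w+2}$. By Lemma \ref{lem_graded}, their parts of weight $w+1$ span the space of all forms of that weight over $K(Y)$.

Choose a basis among these parts, and let $f_0\ne0$ be its determinant with respect to the monomials. Then $f_0\in E_h$ with $h=(2w+2)Q$. By Cramer's rule, the product of $f_0$ with any monomial of weight $w+1$ agrees at all solutions with a polynomial of weight at most $w$ with coefficients in $E_h$. Let $\mathbf m$ be the column of monomials of weight at most $w$. We obtain square matrices $M_i$ with entries in $E_h$ such that
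\[f_0\,x_i'\,\mathbf m=M_i\,\mathbf m\]
at all solutions. One entry of $\mathbf m$ is $1$, so $x_i'$ is a root of $q_i=\det(f_0T-M_i)$. This polynomial has degree at most $Q$ and coefficients in $E_{hQ}$.

Let $s$ be the number of distinct roots of $q_i$ in $F$. The pairs of polynomials $(p,\tilde p)$ over $K(Y)$ with $\deg p\le s$, $\deg\tilde p<s$ and $p\,\partial_Tq_i=\tilde p\,q_i$ form a line, and for a non-zero pair $p$ is a squarefree part of $q_i$. By Cramer's rule there is such a $p=p_i$ with coefficients in $E_{h'}$ for a moderate $h'$.

Let $f$ be the product of $f_0$ and the functions listed in (i). Then (i) holds for a moderate $b$. The leading coefficient of $q_i$ is a unit on $V_f$, so $q_i$ divides a power of $p_i$ in $\mathcal O(V_f)[T]$. This proves (ii).
\end{proof}

\section{Reduction to the first order}\label{sec_firstorder}

We keep the notation of Section \ref{sec_ax} and count the solutions in $V_f$. Put $\mathcal O_h=f^{-h}E_{2bh}\subseteq\mathcal O(V_f)$. By Lemma \ref{lem_poles},
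\[\mathcal O_h\mathcal O_{h'}\subseteq\mathcal O_{h+h'},\qquad\partial_i\mathcal O_h\subseteq\mathcal O_{h+1},\qquad E_{bh}\subseteq\mathcal O_h,\qquad f^{-1}E_b\subseteq\mathcal O_1.\]

\begin{Lem}\label{lem_firstorder}
There are an integer $N\ge1$ with $N/g$ moderate and a finite set $\mathcal G$ of polynomials in $m$ variables, of moderate degree and with coefficients in $\mathcal O_N$, such that $y\in V_f(K)$ is a solution if and only if
\begin{equation}\label{equ_system}
G(y,x_1(y)',\dots,x_m(y)')=0\qquad\text{for all }G\in\mathcal G.
\end{equation}
\end{Lem}
\begin{proof}
The algebra
\[\mathcal B=\mathcal O(V_f)[T_1,\dots,T_u]/(p_1(T_1),\dots,p_u(T_u))\]
is \'etale and free over $\mathcal O(V_f)$. A basis is given by the monomials of degree less than $\deg p_i$ in each $T_i$. Let $\mathcal B_h$ consist of the combinations of this basis with coefficients in $\mathcal O_h$. The derivation $\partial_0+\sum_{j\le u}T_j\partial_j\colon\mathcal O(V_f)\to\mathcal B$ extends uniquely to a derivation $\delta$ of $\mathcal B$, with
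\[\delta T_i=-\frac{(\partial_0p_i)(T_i)+\sum_jT_j(\partial_jp_i)(T_i)}{(\partial_Tp_i)(T_i)}.\]
By Proposition \ref{pro_algebraic}(i), division with remainder and the B\'ezout identity for the resultant, the products of two basis monomials and the elements $1/(\partial_Tp_i)(T_i)$ lie in $\mathcal B_h$ for a moderate $h$. Hence there is a moderate $e$ with
\[\mathcal B_h\mathcal B_{h'}\subseteq\mathcal B_{h+h'+e}\quad\text{and}\quad\delta\mathcal B_h\subseteq\mathcal B_{h+e}\qquad\text{for all }h,h'.\]
We may also assume $T_i\in\mathcal B_e$, so that $\delta^{j-1}T_i\in\mathcal B_{je}$.

Let $l=\lfloor(1+\rho)g\rfloor+1$, and let $\mu$ run over a basis of the Manin maps of $\bar A$ of order $l$ vanishing on $\bar\Gamma$. Substituting $\delta^{j-1}T_i$ for $x_i^{(j)}$ turns $P_\mu$ into an element $\bar P_\mu\in\mathcal B_{(2e+1)l}$, by Lemma \ref{lem_localform}. We take $N=(2e+1)l$. Let $\mathcal G$ consist of the $\bar P_\mu$, the $p_i(T_i)$ for $i\le u$, and the variables $T_i$ for $i>u$.

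Every solution in $V_f$ satisfies the equations of the last two kinds. At any point $y$ satisfying them, the evaluation $\mathcal B\to K$, $T_i\mapsto x_i(y)'$, commutes with the derivations. It therefore sends $\bar P_\mu$ to $\mu(\phi(y))$. Since these $\mu$ define $\bar A^{\bar\Gamma}$, the lemma follows.
\end{proof}

\begin{Lem}\label{lem_count}
The Zariski closure of the set of solutions in $V_f$ has at most $Mg^mv(Y)$ irreducible components, where $M$ is moderate.
\end{Lem}
\begin{proof}
The space $\mathcal O_N$ contains $1,x_1,\dots,x_m$, so it defines a quasi-finite morphism from $V_f$ to a projective space. Let $\overline V$ be the normalization in $K(Y)$ of the closure of the image, and let $H'$ be the pullback of $\mathcal O(1)$. Then $H'$ is ample and globally generated, and $V_f$ is an open subset of $\overline V$ by Zariski's main theorem. We write $v'$ for adjoint volumes with respect to $H'$. Our morphism is given by the linear system $|2bNR|$. Comparing divisors on a common resolution of $\widetilde Y$ and $\overline V$, we get
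\begin{equation}\label{equ_vprime}
v'(\overline V)\le\bigl(1+2(n+2)bN\bigr)^m\,v(Y).
\end{equation}

Let $Z\subseteq\overline V$ be a subvariety of dimension $j\ge1$ which meets $V_f$. We claim that either the solutions are Zariski dense in $Z$, or those in $Z\cap V_f$ are covered by subvarieties $Z_i\subset Z$ of dimension $j-1$ for which $\sum v'(Z_i)/v'(Z)$ is moderate.

Choose a chart of $(Z,H')$ whose section $s_0$ corresponds to $1\in\mathcal O_N$. Denote its coordinates by $z_1,\dots,z_j$, and mark its other data by a superscript $Z$. Functions in $\mathcal O_N$ restrict to elements of $E_1^Z$. In the polynomials of $\mathcal G$ we substitute
\[T_i=\partial_0^Zx_i+\sum_a(\partial_a^Zx_i)\,z_a'.\]
By Lemma \ref{lem_poles}, this yields polynomials in $z_1',\dots,z_j'$ of moderate degree with coefficients in $E_h^Z$, where $h$ is moderate.

Suppose that they have a common zero $\zeta$ in an algebraic closure of $K(Z)$. Extend $\partial$ to this field by $z_a'=\zeta_a$. Then the generic point of $Z$ satisfies \eqref{equ_system}. As $K$ is differentially closed, every non-empty open subset of $Z$ contains a solution.

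Otherwise they generate the unit ideal over $K(Z)$. There are at most $n$ variables, so by the effective Nullstellensatz \cite{Kol88} we can represent $1$ with multipliers of moderate degree. Such a representation solves a linear system with a moderate number of equations. Cramer's rule then gives a non-zero $f_Z\in E_{h'}^Z$, with $h'$ moderate, in the ideal that our polynomials generate over $\mathcal O(V^Z)$. No point of $V^Z_{f_Z}$ maps to a solution, and the claim follows from Proposition \ref{pro_descent}.

Starting from $\overline V$, we apply the claim repeatedly. We stop at subvarieties in which the solutions are dense, and discard those without solutions. The process ends after at most $m$ steps. Since $v'\ge1$, the number of remaining subvarieties is at most a moderate multiple of $v'(\overline V)$. We conclude by \eqref{equ_vprime}.
\end{proof}

\begin{Pro}\label{pro_step}
There is a moderate $M$ such that for every subvariety $Y\subseteq A$ of dimension $m$ with $1\le m\le n$, the set $Y(K)\cap A^\Gamma$ is covered by
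\begin{enumerate}
\item[(i)] at most $Mg^mv(Y)$ special subvarieties contained in $Y$, and
\item[(ii)] subvarieties $Y_i\subset Y$ of dimension $m-1$ with $\sum v(Y_i)\le Mv(Y)$.
\end{enumerate}
\end{Pro}
\begin{proof}
Cosets are special, so we may assume that $Y$ is not a coset. Proposition \ref{pro_descent}, applied to $f\in E_b$, provides the $Y_i$. Let $Z$ be one of the components in Lemma \ref{lem_count}. The points of $\bar A^{\bar\Gamma}$ are dense in the closure of $\phi(Z)$, which is therefore special by Theorem \ref{thm_buium}. Its preimage in $A$ is special and contained in $Y$.

It remains to see that these preimages contain the image of every $y\in V_f(K)$ with $\phi(y)\in\bar A^{\bar\Gamma}$. The fiber of $\phi\colon V_f\to\bar Y$ through $y$ has dimension at least $m-u$ at $y$. As $J(y)\ne0$, the map $(x_{u+1},\dots,x_m)$ from this fiber to $\mathbb A^{m-u}$ is unramified at $y$, and hence dominant. So the fiber contains a point at which these coordinates are rational numbers. That point is a solution with the same image in $\bar A$ as $y$.
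\end{proof}

\section{Proof of Theorems \ref{mainthm} and \ref{thm_general}}\label{sec_proof}

We first prove the bound for the larger group $A^\Gamma$. This form will be needed again in Section \ref{sec_numberfields}.

\begin{Pro}\label{pro_differential}
Let $K$ be differentially closed of characteristic $0$ with field of constants $k$. In the situation of Theorem \ref{thm_general}, the set $X(K)\cap A^\Gamma$ is covered by at most $c(n)^{1+\rho(\Gamma)}d^{n+1}$ special subvarieties contained in $X$.
\end{Pro}
\begin{proof}
We may assume that the set is non-empty and, after a translation by one of its points, that $0\in X$. Let $B$ be the abelian subvariety generated by $X$, and let $p\colon A\to B$ restrict to a non-zero multiple of the identity on $B$. Manin maps take values in a torsion-free group, so $A^\Gamma\cap B(K)\subseteq B^{p\Gamma}$. Since $\rho(p\Gamma)\le\rho(\Gamma)$, we may assume $B=A$.

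Apply Proposition \ref{pro_step} to $X$, then to each of the resulting $Y_i$, and so on. The subvarieties of dimension $n-j$ obtained in this way have total adjoint volume at most $M^jv(X)$. Points are special, so we end with at most $(n+1)M^ng^nv(X)$ special subvarieties. By Lemma \ref{lem_castelnuovo},
\[(n+1)M^ng^nv(X)\le(n+1)M^n\,5^n\,3^{n(n+1)}\,d^{n+1},\]
and the coefficient of $d^{n+1}$ is moderate.
\end{proof}

Now let $k\subseteq K$ be as in Theorem \ref{thm_general}. Since $\Gamma$ has finite rank, we may assume that $K$ has finite transcendence degree over $k$. As in \cite{Bui92}, choose a derivation of $K$ whose field of constants is $k$. The differential closure $\mathcal U$ of $K$ also has field of constants $k$, because $k$ is algebraically closed. Proposition \ref{pro_differential} covers $X(K)\cap\Gamma$ by the required number of special subvarieties of $X_{\mathcal U}$.

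Abelian subvarieties and homomorphisms do not change under extensions of algebraically closed fields. Each of these special subvarieties is therefore of the form $a+Y$, with $a\in A(\mathcal U)$ and $Y$ special over $K$. The conditions
\[(a+Y)\cap\Gamma\subseteq a_1+Y\subseteq X\]
on $a_1\in A$ define a closed subset over $K$ which contains $a$. Hence it has a $K$-point, and we may replace $a$ by this point. Theorem \ref{thm_general} is proved.

If $A$ has trace zero, so do its quotients, and the special subvarieties are the cosets. This gives the first assertion of Theorem \ref{mainthm}. For $\Gamma=A(K)_{\operatorname{tors}}$, every maximal torsion coset of $X$ must occur in the covering, since its torsion points are dense in it. If $A$ is simple and $X\ne A$, the cosets in $X$ are points and $\rho(\Gamma)=r/g$. This proves Theorem \ref{mainthm}. Corollary \ref{cor} follows because every complex quotient of an abelian variety over $\overline{\mathbb Q}$ is defined over $\overline{\mathbb Q}$.

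\section{Proof of Theorem \ref{thm_numberfields}}\label{sec_numberfields}

We follow the strategy of \cite{DGH21} and \cite{GGK21}, using Proposition \ref{pro_differential} to verify non-degeneracy. Let $\mathcal A\to S$ be an abelian scheme over a smooth irreducible quasi-projective variety over $\overline{\mathbb Q}$. Let $\hat h$ be the fiberwise N\'eron--Tate height of a symmetric relatively ample line bundle, and let $h$ be the Weil height of a projective embedding of $S$. Locally on $S(\mathbb C)$, the real coordinates with respect to a basis of periods define the \emph{Betti map} from $\mathcal A(\mathbb C)$ to a real torus. Its fibers are holomorphic local sections. A subvariety $Z$ dominating $S$ is \emph{non-degenerate} if the Betti map has rank $2\dim Z$ at some smooth point of $Z(\mathbb C)$. In this case \cite[Theorem B.1]{DGH21} provides $c_1>0$ and $c_2$ such that
\begin{equation}\label{equ_dgh}
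\hat h(z)\ge c_1h(s)-c_2
\end{equation}
for all algebraic points $z$ of a dense open subset of $Z$, where $s\in S$ is the image of $z$.

Fix $n$ and $d$, and put $N=\lfloor c(n)d^{n+1}\rfloor+1$. Since $A$ is simple, $X-X$ generates $A$. Hence $g$ is bounded in terms of $n$ and $d$ by Lemma \ref{lem_castelnuovo}, and so is $L^g$ by \cite[Section 2.2]{GGK21}. We may thus fix $g>n$ and the type of the polarization. Let $\mathcal A\to S$ be the universal family over a component of the corresponding moduli space with a sufficiently fine level structure. It carries a symmetric line bundle inducing twice the polarization.

Let $\mathcal Z$ be the set of tuples $(s,x_1,\dots,x_N)$ in the $N$-th fiber power of $\mathcal A$ for which the $x_i$ are distinct and lie on a subvariety of the geometric fiber $\mathcal A_s$ of dimension $n$ and degree $d$. Such subvarieties form a bounded family, see \cite[Section 3]{GGK21}, so $\mathcal Z$ is constructible.

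\begin{Lem}\label{lem_nondegenerate}
Let $Z\subseteq\mathcal Z$ be smooth, irreducible and locally closed. If the abelian variety below some $z\in Z(\mathbb C)$ is simple, then the Betti map has rank $2\dim Z$ at some point of $Z(\mathbb C)$.
\end{Lem}
\begin{proof}
Assume that the rank is smaller everywhere. By the constant rank theorem, points arbitrarily close to $z$ lie on components of positive dimension of fibers of the Betti map on $Z$. These components are complex analytic, so none of them is a compact subset of a ball. Hence they meet any given small sphere around $z$. By continuity, the fiber through $z$ meets every such sphere. It therefore contains a non-constant holomorphic germ $(\mathbb C,0)\to(Z,z)$. The projection of this germ to $S$ is non-constant, as the fibers of the Betti map are sections.

Let $K$ be the differential closure of the field of germs of meromorphic functions at $0$. Its field of constants is $\mathbb C$. The germ defines a polarized abelian variety $A'$ over $K$ and $N$ distinct points on a subvariety $X'\subsetneq A'$ of dimension $n$ and degree $d$. The abelian variety $A'$ is simple, since it specializes to a simple one. Its moduli point is non-constant, so it has trace zero.

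Analytically the universal vector extension is $H_1(\mathcal A_s,\mathbb C)/H_1(\mathcal A_s,\mathbb Z)$, and $\ell$ is the Gauss--Manin derivative of a logarithm, see \cite[Appendix]{BP10}. A section with constant Betti coordinates thus has a lift on which $\ell$ vanishes. So all Manin maps vanish at our $N$ points. This contradicts Proposition \ref{pro_differential} with $\Gamma=0$.
\end{proof}

We claim that \eqref{equ_dgh} holds, for suitable constants, at all algebraic points of $\mathcal Z$ lying over simple abelian varieties. Write $\mathcal Z$ as a finite union of smooth irreducible locally closed sets $Z$, each dominating a smooth locally closed subvariety of $S$. The sets without a point over a simple abelian variety can be ignored. The others have non-degenerate closure by Lemma \ref{lem_nondegenerate}, so \eqref{equ_dgh} holds on a dense open subset of each. The claim follows by induction on the dimension, applied to the complements.

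Finally, $h_{\operatorname{Fal}}(\mathcal A_s)\le c_3h(s)+c_4$ for positive constants $c_3,c_4$ by \cite{Fal83}. Hence there are $c_5,c_6>0$, depending only on $n$ and $d$, such that any $N$ distinct points of $X(\overline{\mathbb Q})$ satisfy
\[\sum_{i=1}^N\hat h_L(x_i)\ge c_5\,h_{\operatorname{Fal}}(A)-c_6.\]
Theorem \ref{thm_numberfields} follows with $\epsilon=c_5/N$ and $C=c_6/N+1$.

\end{document}
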